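\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}

\title[Generic transitivity and weighted projective spaces]{Highly generically transitive groups act on weighted projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every faithful, transitive and generically $t$-transitive action of a connected algebraic group on a variety of dimension $n\leq 2t-5$, in any characteristic, is an action on an open orbit of a weighted projective space $\PP(1,\dots,1,d_1,\dots,d_r)$. The bound is sharp, and the action need not be primitive. For groups of finite Morley rank we prove a structure theorem in the range $n\leq 2t-c$, where $c$ is an absolute constant, without assuming the Cherlin--Zilber conjecture. In characteristic $0$ it yields the same classification.
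\end{abstract}

\maketitle

\section{Introduction}

Let a connected algebraic group $G$ over an algebraically closed field act faithfully and transitively on a variety $X$ of dimension $n>0$, and suppose that $G$ has an open orbit on $X^t$. Karhum\"aki and Ramsey \cite{KR} proved that if $t=n+2$, then $X$ is a projective space. We describe $X$ whenever $t\geq (n+5)/2$. It is then an open orbit in a weighted projective space with at least $t-1$ weights equal to $1$.

The question comes from model theory. An action of a group of finite Morley rank on $X$ is \emph{generically $t$-transitive} if there is an orbit on $X^t$ whose complement has smaller rank. The \emph{Cherlin--Zilber conjecture} predicts that infinite simple groups of finite Morley rank are algebraic, and Borovik and Cherlin proposed the following for permutation groups.

\begin{conj}[{\cite[Problem 9]{BC}}]\label{conj}
A connected group of finite Morley rank acting faithfully, transitively and generically $(n+2)$-transitively on a set of rank $n\geq1$ is $PGL_{n+1}(K)$ acting on $\PP^n(K)$.
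\end{conj}

Alt\i nel and Wiscons \cite{AW} settled the case $n=2$. Berkman and Borovik \cite{BB} classified the primitive groups of affine type with $t\geq n+1$. Freitag and Moosa \cite{FM} proved the conjecture in $ACF_0$, using work of Popov \cite{Popov}. It is proved in \cite{KR} in $ACF$, and also under the Cherlin--Zilber conjecture.

As soon as $t<n+2$, imprimitive examples appear in infinite families. The total space of $\mathcal O(d_1)\oplus\dots\oplus\mathcal O(d_r)$ over $\PP^m$ is an open subset of $\PP(1^{m+1},d_1,\dots,d_r)$. If all $d_j\geq2$, the automorphism group of this weighted projective space acts on it transitively and generically $(m+2)$-transitively, because forms of degree at least $2$ take arbitrary values on a projective frame. Our main result says that these examples are typical.

\begin{customthm}{\ref{th:main}}
There is an absolute constant $c$ with the following property. Let $G$ be a connected group of finite Morley rank acting definably, faithfully, transitively and generically $t$-transitively on a set $X$ of rank $n\geq1$. Suppose that one of the following holds:
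\begin{enumerate}
\item[(a)] $(G,X)$ is definable in a model of $ACF$, and $n\leq 2t-5$;
\item[(b)] the Cherlin--Zilber conjecture holds, and $n\leq 2t-5$;
\item[(c)] $n\leq 2t-c$.
\end{enumerate}
Then there are a field $K$ of rank $1$, an integer $m\geq t-2$ and a definable connected nilpotent $U\trianglelefteq G$ such that:
\begin{enumerate}
\item Either $U$ is transitive and $X$ has a quotient $\AAA^m(K)$ on which $G$ induces $ASL_m(K)$ or $AGL_m(K)$; or $X/U=(K^{m+1}\setminus0)/A$, where $A\leq K^*$ is finite or equal to $K^*$, and $G$ induces on $X/U$ the image of $SL_{m+1}(K)$ or of $GL_{m+1}(K)$.
\item In case \textup{(a)}, and also whenever $\operatorname{char}K=0$ and $t\geq7$, the action is definably isomorphic to the action of a group of automorphisms of some $\PP(1^{m+1},d_1,\dots,d_r)$ over $K$ on an open orbit.
\end{enumerate}
\end{customthm}

The case $t=n+2$ of (a) and (b) is the main theorem of \cite{KR}. The bound $2t-5$ is sharp, since $PGL_{t-1}\times PGL_{t-1}$ is generically $t$-transitive on $\PP^{t-2}\times\PP^{t-2}$. In particular, the range in (c) is optimal up to the additive constant. We do not know whether $c=5$ works unconditionally, and we do not compute $c$; so (c) says nothing in small ranks. Nor do we prove (2) in positive characteristic outside $ACF$. Corollary~\ref{cor:n+1} makes the case $t=n+1$ explicit. Corollary~\ref{cor:rank} gives, in $ACF$ or under the Cherlin--Zilber conjecture, the rank bound conjectured in \cite{BB}.

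Section~\ref{s:alg} proves everything except the unconditional classification of the primitive quotients, which occupies Section~\ref{s:free}. Letting symmetric groups act on tori in point stabilisers is an idea of Borovik and Cherlin \cite{BC}. Proposition~\ref{axis} is a nonlinear relative of the pseudoreflection theorem of \cite{BBpseudo}, and its proof adapts the classical use of cross-ratios.

\section{Generically $t$-transitive actions}\label{s:alg}

We begin with notation; see \cite{BN,ABC,PoizatBook} for background. We write $\rk$ for Morley rank. Groups, actions and sections are definable, except for $q$-tori (divisible abelian $q$-groups) and Sylow subgroups. We work in a saturated model, with the parameters of the action and their algebraic closure named. A \emph{torus} is a $q$-torus or a decent torus, $d(T)$ is its definable hull, and $W_G(T)=N_G(T)/C_G(T)$. The \emph{germ} of a set of degree one is its generic type.

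\emph{Primitive} means faithful and definably primitive, so nontrivial normal subgroups of a primitive group are transitive. An action is \emph{natural} if it is $PGL_{m+1}(K)$ on $\PP^m(K)$, or $ASL_m(K)$ or $AGL_m(K)$ on $\AAA^m(K)$, with $\rk K=1$. If it is generically $t$-transitive, then $m\geq t-2$, and $m\geq t-1$ in the affine case. Generic transitivity passes to quotients and to transitive finite covers. In a connected transitive group, an element fixing a generic set acts trivially.

A \emph{minimal cover} of an infinite simple section $S$ is a subgroup $D$ mapping onto $S$, no proper subgroup of which does so. It is connected and perfect. Its nontrivial quotients map onto $S$, and its nontrivial orbits map onto nontrivial $S$-orbits.

\begin{fact}\label{tori}
Let $G$ be connected and let $T\leq G$ be a torus.
\begin{enumerate}
\item $W_G(T)$ is finite and $C_G(T)$ is connected \cite{AB}. Maximal $q$-tori are conjugate in any group, as are maximal decent tori \cite{Cherlin}. Hence the fixed points of $T$ in a transitive $G$-set form finitely many $C_G(T)$-orbits.
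\item Epimorphisms preserve maximal tori and Sylow $2$-subgroups, and map $C_G(T)$ onto the centraliser of the image of $T$ \cite{Frecon,ABC}.
\item The connected component of a Sylow $2$-subgroup is a central product of a unipotent $2$-group and a $2$-torus \cite{ABC}. If $G$ has no nontrivial unipotent $2$-subgroup, every $2$-element lies in a $2$-torus \cite{BuC}.
\item If $G$ has no nontrivial normal unipotent $2$-subgroup, its unipotent $2$-subgroups generate a central product of quasisimple algebraic groups \cite{ABC}.
\end{enumerate}
\end{fact}

\begin{fact}\label{perm}
\begin{enumerate}
\item There is an increasing function $f$ such that a primitive group on a set of rank $n$ has rank at most $f(n)$. If its degree of generic transitivity is $t$, its rank is at most $nt+\binom n2$ \cite{BC}.
\item (Hrushovski) A faithful transitive group on a strongly minimal set either has rank $1$, or is $AGL_1(K)$ or $PGL_2(K)$ in its natural action \cite[Theorem 11.98]{BN}.
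\end{enumerate}
\end{fact}

\begin{fact}\label{lin}
In (1) and (2), let an infinite connected group $H$ act faithfully and irreducibly on an infinite abelian group $V$.
\begin{enumerate}
\item If $H$ has an infinite abelian normal subgroup, the action is linear over a field, with that subgroup scalar \cite{PoizatBook}. If $V$ is torsion-free, the action is linear \cite{LW}.
\item If $H$ is algebraic over $K$ and $V$ has exponent $\operatorname{char}K$, the action is $K$-linear \cite[Theorem 4]{Borovik}.
\item A perfect central extension of a quasisimple algebraic group is algebraic \cite{AC}. A connected group acts on such a group by inner automorphisms \cite{ABC}.
\item A ring of finite Morley rank without nilpotent ideals is a finite product of matrix rings over fields \cite{BR,PoizatBook}. In characteristic $0$, definable subgroups of $K^N$ are subspaces \cite{PoizatBook}.
\item Let $H\leq GL_N(K)$ be infinite and simple. If $\operatorname{char}K>0$, then $H$ is isomorphic to an algebraic group \cite{Poizat}. If $\operatorname{char}K=0$ and $H$ is not closed, then it has no involutions, its elements are semisimple, and its Borel subgroups are abelian, conjugate and cover a generic subset \cite{Poizat,Mustafin,BoBu}.
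\end{enumerate}
\end{fact}

The next fact follows from the known maximal subgroups and small representations of simple algebraic groups \cite{MT,Lubeck}.

\begin{fact}\label{alg}
The least codimension $\nu$ of a proper closed subgroup of a simple algebraic group $S$ of Lie rank $l$ is $l$, $2l-1$, $2l-1$, $2l-2$ in types $A,B,C,D$. It is $5,15,16,27,57$ in types $G_2,F_4,E_6,E_7,E_8$. In particular $\dim S\leq(l+2)\nu$. A proper closed subgroup of $PSL_{l+1}$ of codimension less than $\max(2l-2,l+1)$ fixes a point or a hyperplane of $\PP^l$. A proper closed connected irreducible subgroup of $SL_N$ has dimension at most $N(N+1)/2$.
\end{fact}

\subsection*{Primitive actions with algebraic socle}

\begin{lem}\label{dense}
Let $H$ be a proper Zariski dense subgroup of an adjoint simple algebraic group $S(K)$. Then $\rk K>1$, $H$ has no nontrivial unipotent elements, and $(H^\circ)'$ has no involutions. Hence every proper subgroup of $S(K)$ has corank at least $\nu\rk K$.
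\end{lem}

\begin{proof}
Nontrivial normal subgroups of $H^\circ$ are dense, so a minimal one $H_0$ is simple. In positive characteristic, Fact~\ref{lin}(5) and the Borel--Tits theorem would give $H_0=S(K)$, as $K$ has no proper infinite definable subfield. So $\operatorname{char}K=0$. The definable hull of a unipotent element is closed, hence so is its normal closure in $H$; thus $H$ has no such element except $1$.

By Fact~\ref{lin}(5), $H_0$ has no involutions, and a Borel subgroup $B$ of $H_0$ contains a regular semisimple element. So $N_H(B)^\circ$ is abelian, and $H^\circ/H_0$ is abelian by the Frattini argument. If $\rk K=1$, then $B$ would map onto $K^*$ and contain an involution. Finally, $H$ meets a maximal unipotent subgroup trivially, and that subgroup has dimension at least $\nu$.
\end{proof}

\begin{prop}\label{socle}
Let $G$ be connected, primitive and generically $t$-transitive on a set of rank $n$, with $1\leq n\leq2t-5$. The action is natural in each of the following cases:
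\begin{enumerate}
\item[(i)] $G$ has a simple algebraic normal subgroup;
\item[(ii)] $G$ is linear over a field of rank $1$;
\item[(iii)] the Cherlin--Zilber conjecture holds.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\rk G\geq tn$ and $Z(G)=1$. In case (i), $G=S\times C_G(S)$. If both factors were nontrivial they would be regular, and $\rk G=2n$. So $G=S(K)$. Now $\nu(\nu+5)\leq2t\nu\leq2\dim S$, and by Fact~\ref{alg} this forces type $A_l$. Then $t\leq l+2$, so $l\rk K\leq n\leq2l-1$ and $\rk K=1$. From $n(n+5)\leq2l(l+2)$ we get $n<\max(2l-2,l+1)$. So the action is natural.

In cases (ii) and (iii) a simple normal subgroup is algebraic, by Lemma~\ref{dense} or by hypothesis. So assume $G=V\rtimes H$, with $V$ an abelian minimal normal subgroup and $H$ a point stabiliser. We claim that $H$ acts linearly on $V$.

We use the following observation. Suppose a connected group $H_1$ acts nontrivially and irreducibly on a $K$-space $W$. The additive group $I\subseteq\operatorname{End}_K(W)$ generated by $H_1-1$ is a definable ring, by Zilber's indecomposability theorem. It spans $\operatorname{End}_K(W)$, so it has no nilpotent ideals. By Fact~\ref{lin}(4) its centre is an infinite definable subring of $K$, hence equals $K$.

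In case (ii), $V=[V,H]$ is unipotent. Putting $G$ in block triangular form, we embed $V$ equivariantly in a $KH$-module, and then in an irreducible one. By the observation, $V$ is a subspace.

In case (iii), Fact~\ref{lin}(1) lets us assume that $V$ has exponent $p$ and that $H$ has a quasisimple algebraic normal subgroup $H_1$. Its field $K$ has characteristic $p$, since its root subgroups act nilpotently on $V$. An irreducible $H_1$-submodule $W$ is $K$-linear by Fact~\ref{lin}(2), and $V$ is a sum of $C_H(H_1)$-translates of $W$. So the ring $I$ acts on $V$, and its centre $K$ commutes with $H$. This proves the claim.

Say $V=K^N$. Then $t-1\leq N$, so $N\rk K=n\leq2N-3$. Thus $\rk K=1$ and $N=n\geq3$. Now $\rk H\geq n(n+3)/2>n(n+1)/2+1$. By Fact~\ref{alg} and Lemma~\ref{dense}, $H$ contains $SL_n(K)$.
\end{proof}

\subsection*{Imprimitive actions}
Given an equivariant map from $X$ onto a transitive $G$-set $\Lambda$, we write $G^p$ for the kernel of the action of $G_p$ on the fibre over $p\in\Lambda$.

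\begin{lem}\label{fibre}
Let $G$ be connected and faithful on $X$, and let $N$ be its kernel on $\Lambda$. If $G_0\trianglelefteq G$ lies in the normal closure of $G^p$, then $(G_0\cap N)^\circ$ is solvable. Moreover, a connected solvable normal subgroup of a connected perfect group is nilpotent.
\end{lem}

\begin{proof}
Let $A/A_0$ be an infinite nonabelian chief factor of $G$, with $A\leq N$ connected. If every $A\cap G^p$ covered it, then by taking commutators so would all finite intersections of these groups; but some such intersection is trivial. So $A\cap G^p$, which contains $[A,G^p]$, has central image in the factor. Hence $G^p$ centralises the factor, and so does $G_0$. This proves the first claim.

For the second, suppose the solvable subgroup acts nontrivially on an abelian chief factor. By Fact~\ref{lin}(1) we obtain infinitely many scalars in a perfect linear group, which is impossible.
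\end{proof}

\begin{prop}\label{structure}
Let $G$ be connected, faithful, transitive and generically $t$-transitive on $X$, with $1\leq n=\rk X\leq2t-5$. Suppose every primitive quotient of $X$ is natural. If $n=2t-5$, assume also \textup{(a)} or \textup{(b)}. Then conclusion \textup{(1)} of Theorem~\ref{th:main} holds.
\end{prop}

\begin{proof}
Every nontrivial quotient of $X$ has rank at least $t-2$. Fix a primitive quotient $\Lambda$, of rank $m$, with kernel $N$. Its fibres have rank at most $t-3$. Let $E=K^{m+1}$ if $\Lambda$ is projective and $E=K^m$ if it is affine, so that $G$ maps onto $PSL(E)$. Let $G_0$ be the smallest normal subgroup mapping onto $PSL(E)$. It is connected, perfect and transitive on $\Lambda$. So $X/G_0$ has rank at most $t-3$, and $G_0$ is transitive. If $m=1$ then $n=1$ and we are done by Fact~\ref{perm}(2). Assume $m\geq2$.

We claim that
\begin{equation}\label{trivial}
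\text{every minimal cover $D\leq G_p$ of the quotient $PSL_m(K)$ of $G_p$ lies in $G^p$.}
\end{equation}
Otherwise the fibre has rank at least $m-1$. This forces $\Lambda=\PP^m$, $t=m+2$ and $n=2m-1=2t-5$, and $D$ has an orbit in the fibre which is a finite cover of $\PP^{m-1}$. So $G_p$, which is connected by Fact~\ref{lin}(3), is generically $(m+1)$-transitive on the fibre. By Proposition~\ref{socle}, $G_p/G^p$ is quasisimple of rank $m^2-1$. Thus $N^\circ$ is trivial or a subdirect product of such groups, and it has finitely many connected normal subgroups. So $(N\cap G^p)^\circ$ does not depend on $p$, and is trivial. But then $\rk G\leq2m^2+2m-1<tn$. This proves \eqref{trivial}.

Let $U$ be the connected kernel of $G_0\to PSL(E)$. By \eqref{trivial} and Lemma~\ref{fibre}, $U$ is nilpotent. By Fact~\ref{lin}(3), $G_0/U$ is a quotient of $SL(E)$, and $U=[U,G_0]$. If $\Lambda$ is affine, $U$ is transitive on $\Lambda$, hence on $X$ as before.

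Suppose $\Lambda=\PP(E)$. The image of $[G^p,(G_0)_p]$ in $G_0/U$ is a nonsolvable normal subgroup of a parabolic subgroup. So it contains the derived subgroup, which is the stabiliser of a vector. Hence $X/U=(E\setminus0)/A$ for a definable $A\leq K^*$. The centraliser of $G_0/U$ acts on this set by scalars, and (1) follows.
\end{proof}

\begin{prop}\label{weighted}
In case \textup{(a)}, conclusion \textup{(2)} of Theorem~\ref{th:main} holds.
\end{prop}

\begin{proof}
The group $G$ is algebraic and $X=G/H$. Its primitive images are centreless, hence linear, so Propositions~\ref{socle} and~\ref{structure} apply. As $X$ has no abelian variety as a quotient, $G$ is affine. Let $R$ be its unipotent radical, $P=RH$ and $Y=G/P=X/U$. There are three cases: $Y$ is a point; $Y=\PP(E)$; or $Y$ is a homogeneous $\mathbb G_m$-torsor over $\PP(E)$. In the last two cases $Y=(E\setminus0)/\Delta$, where $\Delta$ is $\mathbb G_m$ or a group scheme $\mu_a$. We may assume $m\geq2$.

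Take a $G$-stable central series $(R_i)$ of $R$ whose factors are vector groups. Each $R_iH/R_{i+1}H$ is a vector group on which $P/R$ acts. By \cite{McNinch}, a vector group acted on by a connected group has a stable filtration with linear quotients. We thus obtain an equivariant tower
\[X=X_k\to\dots\to X_0=Y\]
in which $X_{i+1}\to X_i$ is a torsor under the pullback of a vector bundle $\mathcal M_i=G\times_PM_i$ on $Y$. The group $R$ acts trivially on $\mathcal M_i$.

Suppose $Y$ is not a point. Put $\hat X_i=X_i\times_Y(E\setminus0)$, and let $\hat G$ be the extension of $G$ by $\Delta$ which acts on these varieties. Write $E\setminus0=SL(E)/Q$. We have $\dim M_i\leq t-3<m$, and $Q$ is generated by conjugates of $SL_m$, so $Q$ acts trivially on $M_i$. Hence the pullback of $\mathcal M_i$ to $E\setminus0$ is trivialised by its $SL(E)$-invariant sections, and $\hat G$ preserves the space of these sections.

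Assume inductively that $\hat X_i$ is the product of $E\setminus0$ and an affine space. As $\dim E\geq3$, we have $H^1(\hat X_i,\mathcal O)=0$. As $\Delta$ is diagonalisable, the torsor $\hat X_{i+1}\to\hat X_i$ is $\Delta$-equivariantly trivial. So $\mathcal O(\hat X_{i+1})$ is obtained from $\mathcal O(\hat X_i)$ by adjoining a block of $\Delta$-homogeneous variables $y_j$ with
\begin{equation}\label{triangular}
g\cdot y_j\in\textstyle\sum_lKy_l+\mathcal O(\hat X_i)\qquad(g\in\hat G),
\end{equation}
where the sum is over the same block. In the end $\mathcal O(\hat X_k)=K[x_0,\dots,x_m,y_1,y_2,\dots]$.

If $\Delta=\mathbb G_m$, we claim that each $y_j$ has positive degree $d_j$. Consider the first block where this fails. Its variables of negative degree would define a nonempty proper invariant subset, contradicting transitivity. Its variables of degree $0$ would be transformed affinely among themselves, giving a nontrivial quotient of $X$ of dimension at most $t-3$. This proves the claim. So $X$ is the open subset $x\neq0$ of $\PP(1^{m+1},d_1,\dots,d_r)$, and $G$ acts by graded automorphisms.

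If $\Delta=\mu_a$, choose positive integers $d_j$ congruent to the degrees of the $y_j$ modulo $a$, and equal on the variables of a block which have the same degree. Let them grow so fast from block to block that $g\cdot y_j$ has weighted degree at most $d_j$. Homogenise \eqref{triangular} with a new variable $z$ of degree $a$. Then $X$ is the subset $x\neq0$, $z\neq0$ of $\PP(1^{m+1},a,d_1,\dots)$.

If $Y$ is a point, start the tower with the primitive quotient $\AAA^m$. All the torsors are trivial and \eqref{triangular} holds again. Give the first block degree $1$, choose the other degrees as before, and homogenise with a variable $x_0$ of degree $1$.
\end{proof}

\subsection*{Algebraicity in characteristic zero}
In this subsection $K$ has characteristic $0$ and rank $1$. By Fact~\ref{lin}(4), definable additive maps between $K$-spaces are linear. A torsion-free nilpotent group of finite Morley rank has a definable Lie ring, by the Mal'cev correspondence.

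\begin{lem}\label{module}
If $SL_d(K)$ acts on a connected abelian group $W$, then $[W,SL_d(K)]$ is a rational module.
\end{lem}

\begin{proof}
A root subgroup $\{u(x)\}$ lies in the derived subgroup of a connected solvable group, so it acts nilpotently. Being divisible, it centralises the torsion of $W$, and hence its definable hull $W_0$. The group $W/W_0$ is uniquely divisible, so the logarithm series defines maps $\partial_x=\log u(x):W/W_0\to W$, additive in $x$.

As $w$ and the root vary, the images of the homomorphisms $x\mapsto\partial_xw$ generate $[W,SL_d(K)]$. Finitely many suffice, so this group is a quotient of some $K^N$, that is, a $K$-space. The action is linear and is polynomial on root subgroups, so it is rational.
\end{proof}

\begin{lem}\label{split}
Let $E=K^d$ with $d\geq6$. Every extension of finite Morley rank of $SL(E)$ by $V=S^k(E^*)$, where $k\geq1$, splits definably.
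\end{lem}

\begin{proof}
Let $\tilde T$ be a maximal decent torus of the extension, mapping onto the diagonal torus. Its centraliser $\tilde TV_0$ is abelian, where $V_0$ is the zero weight space. The elements of $\tilde TV_0$ lying over rational diagonal matrices act on the Lie ring of the preimage of any unipotent group generated by root subgroups. They split it into generalised weight spaces. For a root $\alpha=(ij)$ we obtain an extension $\mathfrak g_\alpha$ of $K$ by the weight space $V_\alpha$.

If $V_0=0$, no weight of $V$ lies in the root lattice. Then the groups $\exp\mathfrak g_\alpha$ satisfy the Steinberg relations. Suppose $V_0\neq0$, so that $k=da$ with $a\geq1$. The monomial of weight $\alpha$, or of weight $\alpha+\beta$, has exponent $a$ in every variable not involved in these roots. So a root operator in two such variables is injective on that weight space.

The even permutation matrices lift to a finite group normalising $\tilde T$, since $V_0$ is uniquely divisible. By averaging, choose lifts $e_{ij}\in\mathfrak g_{ij}$ of $1\in K$ which this group permutes. For distinct $i,j,p,q$, the permutation $(ip)(jq)$ negates $[e_{ij},e_{pq}]$ and fixes the monomial of that weight. So $[e_{ij},e_{pq}]=0$.

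The centraliser $\mathfrak r_{ij}$ of $e_{pq}$ in $\mathfrak g_{ij}$ is a complement to $V_{ij}$, so it is a copy of $K$ containing $e_{ij}$. By linearity it does not depend on $(pq)$, and $[\mathfrak r_{ij},\mathfrak r_{pq}]=0$. If $\alpha\neq-\beta$ involve at most three indices, choose $p,q$ outside them. Then $[\mathfrak r_\alpha,\mathfrak r_\beta]$ commutes with $e_{pq}$. So it lies in $\mathfrak r_{\alpha+\beta}$ if $\alpha+\beta$ is a root, and is zero otherwise. Thus the groups $\exp\mathfrak r_\alpha$ satisfy the Steinberg relations.

In either case these groups generate a definable central extension of $SL(E)$ \cite{Steinberg}. It meets $V$ trivially, as $V$ has no nonzero fixed vectors.
\end{proof}

\begin{prop}\label{charzero}
In Proposition~\ref{structure}, suppose $\operatorname{char}K=0$ and $t\geq7$. Then conclusion \textup{(2)} of Theorem~\ref{th:main} holds.
\end{prop}

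\begin{proof}
We keep the notation of that proof; note that $\dim E\geq6$. Let $L\leq G_0$ be a minimal cover of $PSL(E)$, chosen in the affine case to fix the origin of $\Lambda$. It acts transitively on $\PP(E)$ in the projective case and on $E\setminus0\subseteq\Lambda$ in the affine case. The kernel $L^p$ on a fibre covers the stabiliser $Q\leq SL(E)$ of a vector. This follows from \eqref{trivial} in the projective case. In the affine case it holds because the fibres have rank less than $\dim E-2$.

Suppose $N_1=(L\cap U)^\circ$ is nontrivial, and put $W=N_1/N_1'$. By Fact~\ref{lin}(3) we have $W=[W,L]$, so $W$ is a sum of nontrivial irreducible rational modules. Now $N_1\cap L^p$ is a proper normal subgroup of the nilpotent group $N_1$, and contains $[N_1,L^p]$. So $W$ has nonzero $Q$-coinvariants, and therefore has a quotient $S^k(E^*)$ with $k\geq1$. Lemma~\ref{split} contradicts the minimality of $L$. Hence $L$ is a quotient of $SL(E)$, and $G_0=UL$.

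Since $U=[U,G_0]$, Lemma~\ref{module} shows that $U/U'$ is a $K$-space. The other lower central factors are generated by homomorphic images of it, so $U$ is torsion-free. Its Lie ring $\mathfrak u$ is generated by the $K$-space $[\mathfrak u,L]$. So $\mathfrak u$ is a sum of images of $K$-spaces, hence is a Lie algebra over $K$ on which $L$ acts rationally. Therefore $G_0$ is algebraic.

A point stabiliser $H$ in $G_0$ has closed image in $G_0/U$. So $H^\circ$ is generated by unipotent elements, whose definable hulls are closed, and by a maximal decent torus. This torus is closed too, as it maps with finite kernel onto a closed torus. Thus $H$ is closed and $X=G_0/H$ is a variety.

Finally, $G=G_0G_x$. The group $G_x$ acts faithfully on $G_0$ by definable automorphisms. These are algebraic, since $G_0$ is generated by unipotent one-parameter subgroups. The closure of $G_x$ in the algebraic group $\operatorname{Aut}(G_0)$, together with $G_0$, generates a connected algebraic group acting on $X$ and containing $G$. Apply Proposition~\ref{weighted} to it.
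\end{proof}

\section{Removing the Cherlin--Zilber conjecture}\label{s:free}

We now show that primitive groups are natural when $n\leq2t-c$. The aim is to find a large classical section, and to deduce from it that $G$ is linear.

\subsection*{Fixed sets of small corank}

\begin{prop}\label{axis}
Let $G$ be connected and primitive on a set $X$ of rank $n\geq3$. Suppose a connected subgroup fixes pointwise a subset of corank $1$, and either has rank at least $2$ or contains a nontrivial torus. Then $G$ is linear over a field of rank $1$.
\end{prop}

\begin{proof}
Let $Y$ be such a subset of degree one, and let $\Omega$ be the orbit of its germ. For $\omega\in\Omega$, let $Y_\omega$ be the corresponding germ. Let $P_\omega\trianglelefteq G_\omega$ be the connected component of the group of elements fixing a generic point of $Y_\omega$. Say that $x$ is \emph{on} $\omega$ if $P_\omega$ fixes $x$; these points form a set of rank $n-1$. The kernel of $G$ on $\Omega$ is intransitive on $X$, hence trivial. As $\rk G\geq4$, Fact~\ref{perm}(2) gives $r:=\rk\Omega\geq2$.

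We use the following remark. Let $q$ be a stationary extension of corank $1$ of a type over $A$, with canonical base $b$ of rank $\rho$ over $A$. Then the first $\rho$ terms of a Morley sequence in $q$ are independent over $A$, and each lowers the rank of $b$ by one. Indeed, a term which does not lower it shows that $b$ is already algebraic over the earlier terms.

\emph{Lines.} Take $\omega$ generic and a Morley sequence $(y_i)$ in $Y_\omega$. Put $A_i=\acl(y_1,\dots,y_i)$ and $p_i=\tp(\omega/A_i)$, which has rank $r-i$. For $i\leq r-2$, the canonical base $b$ of $p_{i+1}$ has rank at least $2$ over $A_i$. Otherwise $b\in\acl(A_i\omega)$ by the remark. Then $b$ would be algebraic over each of $A_iy_{i+1}$ and $A_iy_{i+2}$, hence over $A_i$, which is false. So by the remark, two independent realisations $a,b$ of $p_{r-1}$ form a generic pair of $\Omega$.

Write $\bar y=(y_1,\dots,y_{r-1})$. By a rank count, the elements of $\Omega$ on which all of $\bar y$ lies form a set of rank $1$. The orbit $G_{\bar y}^\circ b$ is one of the finitely many infinite orbits in this set, so it contains $a$. It also contains the infinite set $P_ab$. Let the \emph{line} $\ell=ab$ be the orbit of $b$ under the connected stabiliser of the germ of this orbit. It is strongly minimal, and any generic pair of $\ell$ spans the same line.

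By Fact~\ref{perm}(2), $G_\ell$ induces $AGL_1(K)$ or $PGL_2(K)$ on $\ell$, with $\rk K=1$. The normal subgroup $P_a$ of $G_a$ is transitive on $\ell\setminus\{a\}$. Hence a point $x$ which is on two elements of $\ell$ is on all of them. If $a$ is generic subject to $x$ being on it, and $b$ is generic, a rank count shows that $ab$ is generic over $x$. So a generic $x$ is on exactly one element of a generic line.

\emph{We have $\rk P_a\geq2$.} Otherwise $P_a$ is a decent torus of rank $1$. Then $D=\langle P_a,P_b\rangle$ induces $AGL_1(K)$ on $\ell$, and its kernel $Z$ is central. The commutator map on the preimage $D_1$ of the translations gives a bi-additive map $\beta:K\times K\to Z$ with $\beta(\lambda u,\lambda v)=\beta(u,v)$ for $\lambda\neq0$. Expanding with $\lambda+\mu$ gives $\beta(\lambda u,\mu v)+\beta(\mu u,\lambda v)=-\beta(u,v)$. The left side is additive in $\lambda$, so $\beta=0$. Thus $D_1$ is abelian, $D=[D_1,P_a]P_a$, and $\rk D=2$.

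A generic $x$ is on an element of $\ell$, so $Dx$ has rank $1$. Hence the germ of $P_ax$ is the same for all generic $a$. It is then stabilised by $G_x$ and by $P_a$, so by $G$. This gives $n=1$, a contradiction.

\emph{Cross-ratios.} Let $o,a,b$ be generic. The stabiliser of $a$ in $P_o$ is infinite, so it moves $b$ to a generic point of $ob$. Thus $G$ is generically $2$-transitive on $\Omega$. We may therefore transport the projective structure of $\ell$ to all lines. Define $c(a,b;x,x')=h(a)/h(b)$, where $h$ is a M\"obius function on $ab$ whose zero and pole are the elements which $x$ and $x'$ are on. This function is $G$-invariant and multiplicative in the pair $(x,x')$.

Fix generic $x,x'$, and omit them from the notation. We claim that
\begin{equation}\label{menelaus}
c(a,b)=c(a,a')\,c(a',b)\quad\text{for generic }a,a',b.
\end{equation}
Choose $o$ generic subject to $x,x'$ being on it. Then choose $a,b$ generic, $a''$ generic in $ab$, and $a'$ generic in $oa''$. Some element of $P_o$ fixes $a$ and sends $a''$ to $a'$, and it fixes $x,x'$. So $c(a,a')=c(a,a'')$, and likewise $c(a',b)=c(a'',b)$. This proves the identity for this triple. Over $a,b,x,x'$, the point $a'$ determines $a''$ through $c(a,a')$, and then determines $o$. So $a'$ has rank $(r-2)+1+1=r$, and the triple is generic.

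Fix generic $b_0,x_0$. For generic $x$, let $f_x$ be the germ of $a\mapsto c(a,b_0;x,x_0)$. By \eqref{menelaus}, on a generic line all the $f_x$ are affine functions of one parameter. So the type of $(f_{x_1}(a),\dots,f_{x_s}(a))$ is closed under generic affine combinations. If the $f_{x_i}$ are linearly independent, this type has rank at least $s-1$. Therefore the $f_x$ span a space $\mathcal V$ of dimension at most $r+1$.

For generic $g$, the linear map $f\mapsto f_{gx_0}\cdot(f\circ g^{-1})$ sends $f_x$ to a multiple of $f_{gx}$, again by \eqref{menelaus}. So the nonconstant map $x\mapsto[f_x]\in\PP(\mathcal V)$ generically intertwines $g$ with a unique projective transformation. The elements with this property form a subgroup, which must be $G$. We obtain a homomorphism $G\to PGL(\mathcal V)$. Its kernel is intransitive, hence trivial.
\end{proof}

\begin{lem}\label{normal}
Let $G$ be connected and transitive on $X$. Let $D\leq G$ be connected and perfect. If $D$ acts nontrivially and fixes pointwise a subset of corank $e$, then $D$ acts nontrivially on some set of rank at most $e$.
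\end{lem}

\begin{proof}
We induct on $e$, and may assume that $G$ is faithful. A connected group has finitely many connected perfect normal subgroups, since each is determined by the nonabelian chief factors it covers. Let $Y$, $\Omega$, $P_\omega$ be as in the last proof, with $Y$ now of corank $e$.

Let $N$ be the kernel of $G$ on $\Omega$. The last term of the derived series of $(P_\omega\cap N)^\circ$ is normal in $N^\circ$, hence in $G$, and it fixes a point. So it is trivial, and $D$ acts nontrivially on $\Omega$.

Replace $(D,Y)$ by its conjugate under a generic element $\delta$, and let $\omega$ be the germ of $Y$. Take a Morley sequence $(y_i)$ in $Y$ over $\delta$, and define $A_i,p_i$ as before. The rank of $p_i$ drops by at most $e$ at each step and eventually reaches $0$. Choose $i$ such that $D$ moves a generic realisation of $p_i$ but fixes a generic realisation $\omega'$ of $p_{i+1}$. Put
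\[e_1=\rk p_i-\rk(\omega'/A_i\delta)\leq e.\]

Let $G_i\geq D$ be the connected stabiliser of $y_1,\dots,y_i$, and $O=G_i\omega'$. The type of $(\omega,y_1,\dots,y_i)$ is invariant under $G$, so $\omega'$ is generic in $O$ over $A_i$ and the code of $O$. Hence $D$ fixes a subset of $O$ of corank at most $e_1$. The largest connected perfect normal subgroup of $G_i$ acting trivially on $O$ is $A_i$-definable. So it is the same for all realisations of $p_i$, and does not contain $D$. If $e_1<e$, we conclude by induction.

If $e_1=e$, the canonical base $b$ of $p_{i+1}$ lies in $\acl(A_i\delta)$. As $\omega$ and $y_{i+1}$ are independent over $A_ib$, we have $\rk(y_{i+1}/A_ib)=\rk Y$. So $\omega\in\acl(A_ib)\subseteq A_{i+1}$. Then $\rk O\leq\rk p_i\leq e$.
\end{proof}

\subsection*{Classical sections}

\begin{prop}\label{up}
Let $G$ be connected, faithful and transitive on a set $X$ of rank $n$. Suppose $G$ has a section $PSL_d(K)$ with $n\leq2d-7$. Then a connected subgroup of rank at least $2$ fixes pointwise a subset of corank $1$.
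\end{prop}

\begin{proof}
Let $L$ be a minimal cover of the section, with connected kernel $N$. By Fact~\ref{alg} and Lemma~\ref{dense}, $\rk K=1$. Up to duality, the stabiliser in $L$ of a generic point fixes a unique point of $\PP^{d-1}$. So there is an equivariant map $\pi$ from a generic subset of $X$ onto $\PP^{d-1}$. Its fibres have rank less than $d-2$, so $L^p$ covers the derived subgroup of the stabiliser of $p$. By Lemma~\ref{fibre}, $N$ is nilpotent.

Fix a hyperplane $H$, and a torus $S\leq L$ mapping onto a group of homologies with axis $H$. Let $L_1\leq C_L(S)$ be a minimal cover of $PSL_{d-1}(K)$. Put $N_0=C_N(S)^\circ$ and $A=[N_0,L_1]$. We show that $A\leq L^p$ for every $p\in H$.

The groups $L_p^\circ$ and $Nd(S)$ act on the fibre over $p$ with the same image. By Fact~\ref{tori}(2), $Q=(L_1)_p^\circ$ acts there as a subgroup of $N_0d(S)$. Hence $[A,Q]\leq[A,N_0](A\cap L^p)$. Let $V=A/[A,N_0]$. The group $L_1$ acts on $V$ through a quotient of $SL_{d-1}(K)$, and $V=[V,L_1]$ by the three subgroups lemma. Since $N_0$ is nilpotent, it suffices to prove that $V=[V,Q]$.

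This quotient of $SL_{d-1}(K)$ is generated by $Q$ and a group $R$ of type $SL_2$ with a Borel subgroup $B\leq Q$. So it is enough to show $[V,R]=[V,B]$. For $v\in V$, consider the function $f_v(Bg)=gv+[V,B]$ on $\PP^1$. Let $V_0$ be the group of those $v$ for which $f_v$ is constant, and suppose $V_0\neq V$.

The group $B'$ acts nilpotently, so there is $v\notin V_0$ with $[v,B']\subseteq V_0$. For $u\in B'$, the constant $f_{uv}-f_v$ vanishes at the fixed point of $B'$. So $f_v$ is constant away from exactly one point. Sums of translates of $v$ then give functions which are constant away from arbitrarily large finite sets. This contradicts the uniform bound on the finite sets in a definable family. So $V_0=V$, as required.

Thus $A$ fixes $\pi^{-1}(H)$ pointwise, and we are done if $\rk A\geq2$. Otherwise $L_1$ centralises $A$, hence $N_0$, and so is a quotient of $SL_{d-1}(K)$. Apply the first paragraph to $L_1$. The connected group of elations with a given axis in $\PP^{d-2}$ lies in $L_1^p$ for all $p$ on the axis. It has rank $d-2\geq2$, and fixes the preimage of the axis pointwise.
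\end{proof}

\begin{lem}\label{linearquot}
Let $C$ be connected and generically $k$-transitive on an infinite set, and let $5\leq u\leq k-10$. Suppose the intersection of the kernels of all linear representations of $C$ has no section $\Alt(u)$. Then $C$ has a section $PSL_d(K)$ with $d\geq k-u-1$.
\end{lem}

\begin{proof}
The group $C$ induces the symmetric group on a generic $u$-tuple. The normal subgroups which induce at least $\Alt(u)$ on it are closed under finite intersections, and under passing to normal subgroups with solvable quotient. Taking Zariski closures, we find a dense homomorphism $\phi$ from $C$ to a simple algebraic group $S(K)$ whose kernel induces no nontrivial permutation of the tuple. Then $\phi(C)'$ contains an involution, so $\phi$ is onto by Lemma~\ref{dense}.

The kernel is not generically $u$-transitive. So for some $i<u$, the stabiliser of $i$ generic points maps onto $S(K)$ and the stabiliser of $i+1$ does not. This gives a generically $(k-i)$-transitive action of $S(K)$. By Fact~\ref{alg}, its Lie rank $l$ is at least $k-u-1\geq9$. So $S$ is classical and has a section $PSL_l(K)$.
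\end{proof}

\subsection*{Weyl groups}
The \emph{width} of a module for a finite group $A$ is the largest number of nonzero orthogonal idempotents in the image of $\mathbb QA$. By \cite{Roquette}, Schur indices of finite $p$-groups are at most $2$.

\begin{lem}\label{width}
Let $G$ be connected, faithful and transitive on a set of rank $n$, and let $T\leq G$ be a $2$-torus. Then $W_G(T)$ acts on $\operatorname{End}(T)\otimes\mathbb Q$ with width at most $n$.

Consequently, for each $w$ there is $u$ such that a connected group without nontrivial unipotent $2$-subgroups, whose simple sections have rank at most $w$, has no section $\Alt(u)$.
\end{lem}

\begin{proof}
Integer multiples $\alpha_i$ of orthogonal idempotents are definable endomorphisms of $d(T)$. Put $D_i=d(\alpha_1T\cdots\alpha_iT)$. Then $D_{i+1}/D_i$ has torsion, because $\alpha_{i+1}$ kills $D_i$. The torsion of $d(T)$ is countable, so the stabiliser in $d(T)$ of a generic point $x$ is torsion-free. Hence the ranks of the orbits $D_ix$ increase strictly.

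For the second statement we may take the group to be simple. Let $P$ be a Sylow $2$-subgroup and $T=P^\circ$. By Fact~\ref{tori}, $P/T$ acts faithfully on $T$, with width at most $w$. Its irreducible complex constituents are monomial of degree at most $2w$, so $P$ has bounded derived length. The Sylow $2$-subgroups of the groups $\Alt(u)$ do not.
\end{proof}

\begin{lem}\label{finite}
Let $s$ be large, let $A$ be finite, and let $\pi:A\to\Alt(s)$ be onto. Let $V$ be a faithful $\mathbb QA$-module of width $w\leq2s$. Then $w\geq s-1$. Moreover, some subgroup which $\pi$ maps onto a point stabiliser fixes a nonzero vector.
\end{lem}

\begin{proof}
We may assume that no proper subgroup maps onto $\Alt(s)$, and that $V$ is simple. Then $A$ is perfect and $\Phi=\ker\pi$ is its Frattini subgroup. In each case below, the first assertion is proved independently of the second.

Suppose an abelian normal subgroup has $b>1$ homogeneous components. Then $b\leq w$, and the stabiliser $A_1$ of a component maps to a proper subgroup of index at most $b$. So $\pi(A_1)$ is a point stabiliser and $b\geq s$. The component has width at most $2$ under $A_1$. By the first assertion, the kernel of $A_1$ on it maps onto $\Alt(s-1)$.

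Otherwise all abelian normal subgroups are cyclic, hence central. Suppose $\Phi$ contains a minimal noncentral normal subgroup $R$. Then $R$ is a $p$-group with cyclic centre, $R/Z(R)$ is elementary abelian of order $p^{2k}$, and the faithful irreducible characters of $R$ have degree $p^k$. So $p^k\leq4s$. Also $A$ acts nontrivially on $R/Z(R)$, so $p^{4k^2}\geq s!/2$. This is impossible for large $s$.

Thus $A$ is $\Alt(s)$ or its double cover, whose Schur indices are at most $2$ \cite{Turull}. For large $s$, the only nontrivial irreducible character of degree at most $4s$ is the standard one, by \cite{Rasala} and Schur's formula for the spin degrees. Both assertions hold for it.
\end{proof}

\begin{prop}\label{toral}
There is a constant $c_1$ with the following property. Let $B\leq G$ be connected groups, with $B$ of corank $n\leq2s-c_1$. Let $T\leq B$ be a $2$-torus and $A\leq W_G(T)$. Suppose $\pi:A\to\Alt(s)$ is onto, but its restriction to $A\cap W_B(T)$ is not. Then $G$ has a section $PSL_s(K)$.
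\end{prop}

\begin{proof}
Take $c_1\geq9$ so large that Lemma~\ref{finite} applies, and induct on $n$. By passing to two consecutive terms of a maximal chain, we may assume that $B$ is a maximal connected subgroup. It is not normal, since $G\neq BC_G(T)$. So $G$ induces a primitive group on $X=G/N_G(B)$. The kernel lies in $BC_G(T)$, so by Fact~\ref{tori}(2) the hypotheses pass to the quotient. Assume therefore that $G$ is faithful.

By Lemmas~\ref{width} and~\ref{finite}, $n\geq s-1$, and some $A_1\leq A$ mapping onto a point stabiliser centralises a nontrivial subtorus $S\leq T$. After conjugating in $A$, we may assume $\pi(A_1)\not\leq\pi(A\cap W_B(T))$. The torus $S$ fixes pointwise an orbit of $C_G(S)$, whose rank $n'<n$ is the corank of $C_B(S)$ in $C_G(S)$.

If $n'=n-1$, Proposition~\ref{axis} applies. If $n'\leq n-2$, then by induction $C_G(S)$ has a section $PSL_{s-1}(K)$, and Propositions~\ref{up} and~\ref{axis} apply. So $G$ is linear over a field of rank $1$.

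Now $W_G(T)$ is a section of the Weyl group of the Zariski closure of $G$. So some simple quotient of this closure has a Weyl group involving $\Alt(s)$, and hence a Levi subgroup of type $A_{s-1}$. By Lemma~\ref{dense}, $G$ maps onto that quotient.
\end{proof}

\subsection*{The induction}
Let $G$ be connected, transitive and generically $t$-transitive on a set $X$ of rank $n$. For $k\leq t$, let $O_k$ be its generic orbit on $X^k$. A subset of $X$ may contain a tuple from $O_k$ even though its own generic $k$-tuples lie outside $O_k$. The next lemma controls this.

\begin{lem}\label{loss}
Let $Y$ be an orbit of a connected subgroup $C$, and let $k<t$. Suppose generic $k$-tuples of $Y$ lie in $O_k$, and generic $(k+1)$-tuples do not lie in $O_{k+1}$. Then there is a connected $M\geq C$, with an orbit $Z\supseteq Y$ of corank $e'\geq1$, such that
\[\rk(G/M)\leq ke'+\tbinom{e'}2\]
and a generic $(k+1)$-tuple of $Y$ is $M$-conjugate to one of $Z$.
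\end{lem}

\begin{proof}
Let $g\in G$ be generic, and let $(y_i)$ be a Morley sequence in $gY$ over $g$. Put $r_i=\rk(y_{i+1}/y_1\dots y_i)$, so that $n=r_{k-1}>r_k\geq r_{k+1}\geq\cdots$. Take the least $i\geq k$ with $r_i=r_{i+1}$, and write $r_i=n-e'$.

By indiscernibility, the strong types of the $y_j$ over $i$ other terms are all parallel. Their canonical base $b$ is algebraic over any $i$ terms, hence over $g$. The terms $y_1,\dots,y_{i+2}$ are independent over $b$, each of rank $n-e'$. Therefore
\[\rk(b)=\sum_{j<i}(r_j-r_i)\leq ke'+\tbinom{e'}2.\]

The element $b_0=g^{-1}b$ is algebraic over $g$, and also over $hg$ for an independent generic $h$. So it is algebraic over $\emptyset$, and by construction it is fixed by $C$. Let $M=G_{b_0}^\circ$ and $Z=MY$. Then $\rk(G/M)=\rk(b)$. Over $\acl(b)$, the element $g$ is generic in $gM$, so $y_1,\dots,y_{k+1}$ are independent generic points of $gZ$.
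\end{proof}

\begin{thm}\label{primitive}
There is a constant $c$ such that every connected, primitive, generically $t$-transitive group on a set of rank $n$, with $1\leq n\leq2t-c$, is natural.
\end{thm}

\begin{proof}
We induct on $n$. No constant below depends on $c$, which we take sufficiently large. Then $t$ is large, and so is $n$ by Fact~\ref{perm}(1). By Propositions~\ref{up}, \ref{axis} and~\ref{socle}, it suffices to find a section $PSL_d(K)$ with $t-d$ bounded above by an absolute constant.

\emph{Step 1: unipotent $2$-subgroups.} Suppose $G$ has a nontrivial one. By Fact~\ref{tori}(4) and Proposition~\ref{socle}(i), we may assume $G=V\rtimes H$, with $V$ an elementary abelian $2$-group. Since $2$-tori and normal unipotent $2$-subgroups of $H$ centralise $V$, there are none. By Fact~\ref{tori}(3,4), $H$ maps onto a product of simple algebraic groups, and the connected kernel has no involutions. Lemma~\ref{linearquot} applies with $u=5$. So we may assume that $G$ has no nontrivial unipotent $2$-subgroup.

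\emph{Step 2: the torus.} Let $(x_1,\dots,x_t)$ be generic, and let $H_i$ be the stabiliser of $x_1,\dots,x_i$. Whenever a subgroup fixes some of these points, we call it a stabiliser in the pointwise sense. The connected stabiliser of any $j$ of them induces the symmetric group on any set of the others. In particular $H_{t-2}$ contains a nontrivial $2$-torus.

Put $s=t-1$ if $H_{t-1}$ contains a nontrivial $2$-torus, and $s=t-2$ otherwise. Let $T$ be a maximal $2$-torus of $H_s$, and $F=\{x_1,\dots,x_s\}$. By the Frattini argument, $N_G(T)$ induces the symmetric group on $F$. So $C_G(T)$ induces either the trivial group or at least $\Alt(F)$.

In the first case we obtain $A\leq W_G(T)$ and an epimorphism $\pi:A\to\Alt(s)$ which is trivial on $A\cap W_{H_s^\circ}(T)$. Proposition~\ref{toral} applies to some pair $H_{i+1}^\circ\leq H_i^\circ$, and we are done.

So assume that $C_G(T)$ induces at least $\Alt(F)$. Let $I\subseteq F$ with $|F\setminus I|\geq3$. The normaliser of $T$ in $G_I^\circ$ induces the symmetric group on $F\setminus I$. Taking commutators, we see that the connected group $C_{G_I^\circ}(T)$ induces at least $\Alt(F\setminus I)$.

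Let $C$ be generated by the groups $C_{G_x^\circ}(T)$ for $x\in F$, and put $Y=Cx_1\supseteq F$. The torus $T$ fixes $Y$ pointwise. The set $F$ embeds in every nontrivial quotient of $Y$, since the stabiliser of a block containing $F$ contains the generators of $C$. Let $e$ be the corank of $Y$. By Proposition~\ref{axis} we may assume $e\geq2$.

We will repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] We are done if some subgroup has a natural action in which $F$ embeds with $\Alt(F)$ induced.
\end{itemize}
Indeed, $F$ is then a uniform configuration in projective space, of some linear rank $\rho$. A projective transformation fixing $\rho+1$ of its points fixes their span pointwise. So $\rho\geq s-3$, and there is a section $PSL_d(K)$ with $d\geq t-6$.

\emph{Step 3: reduction to bounded corank.} Let $k\leq s$ be maximal such that generic $k$-tuples of $Y$ lie in $O_k$, and put $\lambda=s-k$. By Fact~\ref{tori}(1), $C$ has finitely many orbits on $Y^k\cap O_k$, so it is generically $k$-transitive on $Y$. If $e\geq2(t-k)$, induction applies to a primitive quotient of $Y$, and $(*)$ finishes the proof. This covers the case $s=t-1$, $\lambda=0$.

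In all other cases Lemma~\ref{loss} applies, because $H_{t-1}$ contains no $2$-torus when $s=t-2$. We obtain $M$, $Z$ and $e'\leq e$, and $M$ is generically $k$-transitive on $Z$. For $l<s$, let $a_l$ be the rank of the orbit of $x_{l+1}$ under $M\cap H_l$, and put $\delta_l=n-e'-a_l$. The sequence $\delta_l$ is nonnegative and nondecreasing. For $l\geq k$ we have $\delta_l\geq1$, since generic $(k+1)$-tuples of $Z$ lie outside $O_{k+1}$.

Let $\rho$ be the corank of $M\cap H_s$ in $H_s$. Then $\rk(G/M)=\rho+\sum_{l<s}(n-a_l)$, so
\begin{equation}\label{ineq}
\lambda e'+\sum_{k\leq l<s}\delta_l+\rho\leq\tbinom{e'}2.
\end{equation}
If $\lambda\geq1$, this gives $e'\geq2\lambda+2$, which settles the case $s=t-1$. We may therefore assume
\[s=t-2\quad\text{and}\quad e\leq2\lambda+3.\]

Suppose $a_l=a_{l+1}$ for some $l$ with $k\leq l\leq s-4$. For $I\subseteq F$ of size $l$ or $l+1$, the $M_I^\circ$-orbits containing $F\setminus I$ then all have the same germ. Its connected stabiliser in $M$ induces $\Alt(F)$, and has an orbit of rank $a_l$ containing $F$. The tuple $(x_1,\dots,x_{l+2})$ has a generic orbit there. As $l+2\geq t-\lambda$ and $a_l\leq n-2\lambda$, induction and $(*)$ apply.

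Otherwise $\sum\delta_l\geq\binom{\lambda-1}2$ when $\lambda\geq1$. Since $\binom{e'}2-\lambda e'\leq2\lambda+3$, inequality \eqref{ineq} gives $\lambda\leq7$, $e\leq17$ and $\rho\leq17$.

\emph{Step 4: the normal closure of $T$.} Suppose $e'=1$. Then $\lambda=\rho=0$, so $H_s^\circ\leq M$, and the orbit $H_{s-1}^\circ M/M$ has rank $1$. The group $H_{s-1}^\circ$ is generically $3$-transitive on it, so induces $PGL_2(K)$. Then $H_{t-1}^\circ$ maps onto $K^*$ and contains a nontrivial $2$-torus, a contradiction. Hence $e'\geq2\lambda+2$, and $Y$ has corank at most $1$ in $Z$.

Let $\bar Z$ be a primitive quotient of $Z$. The map $Y\to\bar Z$ is nonconstant, so $F$ embeds in $\bar Z$. If the fibres of $Z\to\bar Z$ have rank at least $2$, then $\rk\bar Z\leq n-2(t-k)$, and induction applies. If $T$ acts nontrivially on $\bar Z$, then Propositions~\ref{axis} and~\ref{socle} apply, as $\rk\bar Z\leq2k-c+2$. In both cases we finish by $(*)$.

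So the normal closure $Q$ of $d(T)$ in $M$ has orbits of rank at most $1$ on $Z$. As $M=QC_M(T)$, it is generated by the $Q$-conjugates of $d(T)$. A minimal cover of a simple section of $Q$ either acts nontrivially on an orbit of rank $1$, or fixes $Z$ pointwise. By Lemma~\ref{normal}, all simple sections of $Q$ have rank at most $f(17)$.

Some $2$-element of $H_s^\circ$ swaps $x_{t-1}$ and $x_t$, and it is conjugate into $T$. So there is a pair $(x,x')$ in the generic $H_s^\circ$-orbit on $X^2$ with $x'\in Tx$. The group $(M\cap H_s)_x$ preserves $O=Qx$, and its orbit through $x'$ has corank at most $\rho$. Thus $O$ has corank at most $17$.

\emph{Step 5: linearisation.} Let $C_0$ be the intersection of the kernels of all linear representations of $C$. We claim that the simple sections of $C_0$ have rank at most $f(f(17))$. Otherwise let $D\leq C_0$ be a minimal cover of a larger one. It acts trivially on every set of rank at most $f(17)$.

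We show that $D$ centralises $Q$, descending a series of connected normal subgroups of $M$ which cannot be refined. Suppose $D$ centralises $Q/V$, where $V$ is the next factor and we work modulo the term below it. If $D$ centralises $V$ too, then it centralises $Q$, being perfect. This is the case if $V$ is nonabelian, since then $\rk V\leq f(17)$.

Let $V$ be abelian. If $[V,Q]=1$, then for $g\in D$ the map $q\mapsto[q,g]$ is a homomorphism which kills $T$, and hence kills $Q$. Otherwise $V=[V,Q]$ is the sum of the $Q$-translates of $[V,T]$. As $V$ has no unipotent $2$-subgroup, the norm map of a large finite subgroup of $T$ shows that $T$ acts nontrivially on every infinite $C$-composition factor of $[V,T]$. Since $d(T)$ is central in $C$, these factors are linear by Fact~\ref{lin}(1). So $D$ centralises them, and hence centralises $[V,T]$. As $D$ commutes with the action of $Q$ on $V$, it centralises $V$.

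Thus $D$ centralises $Q$. The $D$-translates of $O$ are $Q$-orbits, so they form a family of rank at most $17$, and $D$ preserves $O$. The centraliser of a transitive group is a section of that group. So $D$ acts on $O$ through a section of $Q$, and therefore trivially. This contradicts Lemma~\ref{normal} and proves the claim.

By Lemma~\ref{width}, $C_0$ has no section $\Alt(u)$ for some absolute constant $u$. As $k\geq t-9$, Lemma~\ref{linearquot} gives the required section.
\end{proof}

\begin{thm}\label{th:main}
The theorem stated in the introduction holds, with the constant $c\geq6$ of Theorem~\ref{primitive}.
\end{thm}

\begin{proof}
Every primitive quotient of $X$ is generically $t$-transitive and has rank at most $n$. It is natural, by Proposition~\ref{socle} in cases (a) and (b), and by Theorem~\ref{primitive} in case (c). Now (1) is Proposition~\ref{structure}, and (2) follows from Propositions~\ref{weighted} and~\ref{charzero}.
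\end{proof}

We end with two consequences. For $a\geq1$, let $\Gamma_a=S^a(K^n)^*\rtimes GL_n(K)/\mu_a$. It acts on the total space of $\mathcal O(a)$ over $\PP^{n-1}$.

\begin{cor}\label{cor:n+1}
Let a connected algebraic group act faithfully, transitively and generically $(n+1)$-transitively on a variety of dimension $n\geq3$. Then, up to definable isomorphism, it is $PGL_{n+1}$ on $\PP^n$, or $AGL_n$ on $\AAA^n$, or a subgroup of some $\Gamma_a$. In characteristic $0$, the subgroups which occur are exactly $\Gamma_a$ for $a\geq1$ and $\Gamma_a'$ for $a\geq2$.
\end{cor}

\begin{proof}
We have $m\geq n-1$. The groups $ASL_n$ and $GL_n$ have dimension less than $n(n+1)$. So the proof of Proposition~\ref{weighted} leaves only $\PP^n$, $\AAA^n$ with $AGL_n$, and the total space of some $\mathcal O(a)$.

In the last case the group maps onto $PGL_n$ and meets $S^a(K^n)^*$ nontrivially. In characteristic $0$ this module is irreducible, so the group is $\Gamma_a$ or $\Gamma_a'$. The group $\Gamma_1'$ is too small. In the remaining cases, the stabiliser of a projective frame has an open orbit on the product of the $n+1$ fibres over it.
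\end{proof}

\begin{cor}\label{cor:rank}
In $ACF$, or under the Cherlin--Zilber conjecture, a connected primitive group on a set of rank $n\geq1$ has rank at most $n(n+2)$. Equality holds only for $PGL_{n+1}(K)$ on $\PP^n(K)$. Unconditionally, Conjecture~\ref{conj} holds for $n\geq c-4$.
\end{cor}

\begin{proof}
If the action is not natural, its degree of generic transitivity satisfies $2t\leq n+4$. Fact~\ref{perm}(1) then bounds the rank by $n^2+3n/2$. For the last statement, take $t=n+2$ in Theorem~\ref{th:main}(1). Then $m=n$ and $X/U=\PP^n(K)$, so $U$ is trivial.
\end{proof}

\end{document}
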